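# Triangles in pentagon-free graphs

Claude

*Autonomous unpublished manuscript*

## Abstract

In 2008, Bollobás and Győri studied the largest number of triangles in an $n$-vertex graph with no cycle of length 5. They showed that it has order $n^{3/2}$, and they constructed such graphs with $(\frac1{3\sqrt3}+o(1))n^{3/2}$ triangles. The constant in their upper bound has since been lowered several times, to $\frac1{2\sqrt6}$.

We prove that their construction is asymptotically optimal. We first treat an easy case, where a count of paths of length 2 gives the answer. For a general graph we carry out the same count with weights, and finish with a weighted form of Mantel's theorem. We also find the asymptotic maximum number of edges that lie in triangles.

## 1 Introduction

A graph is *pentagon-free* if it contains no cycle of length 5. Let $t(G)$ be the number of triangles in $G$, and let $t(n)$ be its maximum over pentagon-free graphs with $n$ vertices. Bollobás and Győri [3] proved that
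$$\Big(\frac1{3\sqrt3}+o(1)\Big)n^{3/2}\le t(n)\le\Big(\frac54+o(1)\Big)n^{3/2}.$$

**Definition 1 (Book).** A *book* is a collection of triangles with a common edge. This edge is the *spine*, and the remaining vertices are the *pages*.

**Example.** Take a bipartite graph with no 4-cycle, with at most $n/3$ vertices on each side and $(1+o(1))(n/3)^{3/2}$ edges. Incidence graphs of projective planes provide one. Replace every vertex on one side by two adjacent copies. These pairs are the spines of books, and each original edge has become a triangle.

The spines are disjoint and the pages form an independent set. A pentagon would therefore consist of two pages, a whole spine, and one vertex of another spine. That would give a 4-cycle in the original graph. This is the construction behind the lower bound in [3].

The constant $5/4$ was lowered to $\sqrt3/2$ by Alon and Shikhelman [2], to $1/(2\sqrt2)$ by Ergemlidze, Győri, Methuku and Salia [5], and to slightly below $1/(3\sqrt2)$ by Ergemlidze and Methuku [6]. The best bound known to us is that of Lv, He and Lu [12], with constant $1/(2\sqrt6)\approx0.2041$. The construction gives $1/(3\sqrt3)\approx0.1925$. We close this gap.

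**Theorem 1.** $\displaystyle t(n)=\Big(\frac1{3\sqrt3}+o(1)\Big)n^{3/2}.$

**Theorem 2.** *The largest number of edges lying in triangles in a pentagon-free graph with $n$ vertices is $\big(\frac2{3\sqrt3}+o(1)\big)n^{3/2}$.*

Our path count resembles the method of Fitch [7] for partial shadows. He bounds the size of a 3-graph by counting its paths of length 2 in two ways. Convexity at the centres gives many paths. On the other hand, a pair of endpoints carries boundedly many paths, and the pairs carrying the most have a rigid shape. For higher uniformities he gives the paths unequal weights.

We apply a similar count to the triangles of a pentagon-free graph, choosing the weights from the way the spines overlap. The unweighted double count goes back to Kővári, Sós and Turán [11].

Two other ideas are borrowed. Passing to a bounded template and applying Mantel's theorem there follows Allen, Keevash, Sudakov and Verstraëte [1]. We build the template by the method of Conlon, Fox, Sudakov and Zhao [4]. The weights, and the form of Mantel's theorem that they require, are the new ingredients.

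**Remark.** The proof uses the regularity lemma, so the $o(1)$ term tends to zero very slowly. We do not address the related problem from [3] on 3-graphs with no Berge pentagon.

## 2 Triangles and 4-cycles

From now on, $G$ is a pentagon-free graph on a set $V$ of $n$ vertices, and $n$ is large. We delete all edges that lie in no triangle. Write $d(x)$ for the degree of $x$, and $\operatorname{cod}(x,w)$ for the number of common neighbours of $x$ and $w$. In particular $\operatorname{cod}(x,x)=d(x)$.

**Lemma 1.**

(a) *If $xzwz'$ is a 4-cycle and $xw$ is not an edge, then $xzz'$ is the only triangle containing $xz$. Hence distinct non-adjacent vertices have at most two common neighbours.*

(b) *A vertex $x$ lies in at most $d(x)$ triangles. The sum of $\operatorname{cod}(x,w)$ over all $w$ equal or adjacent to $x$ is at most $3d(x)$.*

(c) *We have $e(G)\le n^{3/2}$ and $\sum_x d(x)^2\le3n^2$.*

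(d) *In every triangle, either two of the edges lie in no other triangle, or each edge lies in exactly two triangles.*

*Proof.* (a) The edge $xz$ lies in some triangle $xzy$, and $y\ne w$. If $y\ne z'$, then $xyzwz'$ is a pentagon. A third common neighbour of $x$ and $w$ would also have to equal $y$.

(b) The neighbourhood of $x$ contains no path on four vertices. Its components are therefore stars and triangles, so it spans at most $d(x)$ edges. The sum in question is $d(x)$ plus twice this number of edges.

(c) By (a) and (b),
$$4e(G)^2/n\le\sum_xd(x)^2=\sum_{x,w}\operatorname{cod}(x,w)\le2n^2+6e(G).$$
Both bounds follow for large $n$.

(d) Suppose two edges of a triangle $abc$ lie in further triangles $abx$ and $acy$. Then $x=y$, as otherwise $axbcy$ is a pentagon. So $abc$ lies in a $K_4$. An edge of a $K_4$ lies in no third triangle, since that would also create a pentagon. ∎

## 3 The case where the spines are disjoint and contain no pages

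Suppose that $V=X\cup Y$, where $X$ is independent and $Y$ induces a perfect matching. By Lemma 1(a), two non-adjacent vertices of $Y$ have at most one common neighbour in $X$. Counting paths of length 2 with centre in $X$ gives
$$\frac{(2t(G))^2}{|X|}\le\sum_{p\in X}d(p)^2\le|Y|^2+O(n^{3/2}).$$
Since $|X||Y|^2\le4n^3/27$, Theorem 1 holds for these graphs.

Two things can go wrong in general. A vertex may lie on one spine and be a page of another, and a vertex may lie on many spines. The weights in the next section deal with both.

## 4 The general case

### 4.1 We find a bounded template

A *template* for a graph is a partition of its vertices, together with a graph $\mathcal C$ on the parts that has no closed walk of length 5. Then $\mathcal C$ also has no loops or triangles. An edge is *good* if it joins two parts that are adjacent in $\mathcal C$.

We use the following standard consequence of Szemerédi's regularity lemma (see [10]).

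> For every $\eta'>0$ there are $\kappa>0$ and $K'$ with the following property. Every sufficiently large $n$-vertex graph with at most $\kappa n^5$ closed walks of length 5 has a template with at most $K'$ parts in which all but $\eta'n^2$ edges are good.

To see this, take for $\mathcal C$ the reduced graph of a regular partition. By the counting lemma, a closed walk of length 5 in $\mathcal C$ would give more than $\kappa n^5$ such walks in the graph.

We need a sparse version. Its proof follows the method of [4].

**Lemma 2.** *For every $0<\eta<1$ there is $K$ such that, for large $n$, the graph $G$ has a template with at most $K$ parts in which all but $\eta n^{3/2}$ edges are good.*

*Proof.* Put $D=12/\eta$, $\delta=\eta/4$ and $\eta'=\eta^2/144$. Take $\kappa$ and $K'$ as above, and put $\varepsilon=\kappa\delta^5/(6D^2)$.

Obtain $G'$ from $G$ by deleting the edges at vertices of degree greater than $D\sqrt n$. By Lemma 1(c), this deletes at most $\eta n^{3/2}/4$ edges. Let $f$ be $\sqrt n$ times the adjacency function of $G'$. All expectations are over independent uniform vertices.

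**Step 1: Weak regularity.** For a partition $P$, let $f_P$ be obtained by averaging $f$ over each product of two parts. Let $d_U(z)$ count the $G'$-neighbours of $z$ in $U$. By Cauchy–Schwarz and Lemma 1(a),(b),
$$\mathbb E f_P^2\le\frac1n\sum_{U\in P}\frac1{|U|}\sum_z d_U(z)^2\le\frac1n\sum_{U\in P}\big(2|U|+3D\sqrt n\big).$$
So $\mathbb E f_P^2\le3$ whenever $|P|$ is bounded and $n$ is large.

The energy increment argument of Frieze and Kannan [8] now gives a partition $P$ with at most $4^{3/\varepsilon^2}$ parts such that
$$\big|\mathbb E\,(f-f_P)(x,y)\,a(x)b(y)\big|\le\varepsilon\qquad\text{for all }a,b:V\to[0,1].$$
Indeed, if this fails then it fails for two indicator functions. Refining by them multiplies $|P|$ by at most 4 and increases $\mathbb E f_P^2$ by at least $\varepsilon^2$.

Let $\Gamma=\{(x,y):f_P(x,y)\ge\delta\}$ and $f^*=\delta1_\Gamma$. Since $f^*\le f_P$, we have
$$\mathbb E\,f(x,y)a(x)b(y)\ge\mathbb E\,f^*(x,y)a(x)b(y)-\varepsilon\qquad\text{for all }a,b:V\to[0,1].\tag{1}$$

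**Step 2: $\Gamma$ has few closed walks of length 5.** For $0\le i\le5$, let $\tau_i$ be the expectation of the product of five functions around a 5-cycle, where the first $i$ are $f^*$ and the rest are $f$.

Every closed walk of length 5 in $G$ consists of a triangle and a step out and back. By Lemma 1(b),(c) there are $O(n^2)$ such walks, so $\tau_0=o(1)$.

For $i<5$ we can write
$$\tau_i=\mathbb E\,f(x,y)\alpha(y,z)\beta(z,x),\qquad\tau_{i+1}=\mathbb E\,f^*(x,y)\alpha(y,z)\beta(z,x).$$
Here each of $\alpha,\beta$ has the form $\mathbb E_w f_1(\cdot,w)f_2(w,\cdot)$ with $f_1,f_2\in\{f,f^*\}$. Its averages over either variable are at most $D^2$.

If $f_1$ or $f_2$ is $f^*$, this function is at most $D$ everywhere. Otherwise it is the codegree in $G'$. By Lemma 1, the codegree is at most 2 except on pairs that are equal or adjacent in $G$, and those pairs contribute $o(1)$ to its expectation. Thus $\hat\alpha=\min(\alpha,D)$ and $\hat\beta=\min(\beta,D)$ satisfy $\mathbb E(\alpha-\hat\alpha)=o(1)$ and $\mathbb E(\beta-\hat\beta)=o(1)$.

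Applying (1) for each fixed $z$, and then using $f^*\le1$, we get
$$\tau_i\ge\mathbb E f\hat\alpha\hat\beta\ge\mathbb E f^*\hat\alpha\hat\beta-D^2\varepsilon\ge\tau_{i+1}-D^2\varepsilon-o(1).$$
Hence $\tau_5\le6D^2\varepsilon$. This says that $\Gamma$ has at most $\kappa n^5$ closed walks of length 5.

**Step 3: Returning to $G$.** Take a template for $\Gamma$, ignoring loops, with at most $K'$ parts. Let $Q$ be the common refinement of its partition and $P$.

Let $Z$ be the set of pairs in $\Gamma$ whose parts are not adjacent in the template. It is a union of products of parts of $Q$, and it has measure at most $3\eta'$. Therefore
$$\mathbb E f1_Z=\mathbb E f_Q1_Z\le\sqrt{3\cdot3\eta'}=\eta/4,\qquad\mathbb E f1_{\Gamma^c}=\mathbb E f_P1_{\Gamma^c}\le\eta/4.$$
So at most $\eta n^{3/2}/2$ edges of $G'$ fail to be good. Together with the deleted edges, this proves the lemma. ∎

### 4.2 Paths of length 2 from a spine

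Fix $\eta$ and a template from Lemma 2. No triangle has three good edges. We *keep* a triangle if it has two good edges, each lying in no other triangle of $G$.

By Lemma 1(d), every other triangle contains an edge that is not good and lies in at most two triangles. So the number $t'$ of kept triangles satisfies
$$t(G)\le t'+2\eta n^{3/2}.\tag{2}$$

In a kept triangle, the common vertex $p$ of the good edges is the *page*, and the third edge $uu'$ is the *spine*. From here on these words refer only to kept triangles. Let $H$ be the graph formed by the good edges of kept triangles, oriented as $u\to p$ and $u'\to p$. Each edge of $H$ lies in just one triangle, so the orientation is well defined. Paths in $H$ may ignore the orientation.

**Lemma 3.** *Let $uu'$ be a spine, and let $w$ be neither equal nor adjacent in $G$ to $u$ or $u'$. There are at most two paths $xzw$ in $H$ with $x\in\{u,u'\}$. If there are two, then either they have the same centre $z$, or both have the form $x\leftarrow z\to w$.*

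*Proof.* Paths $uzw$ and $u'z'w$ with $z\ne z'$ form a pentagon together with the edge $uu'$. So paths with different starting points have the same centre.

Now consider paths $xzw$ and $xz'w$ with $z\ne z'$. By Lemma 1(a), the triangle containing $xz$ is $xzz'$. Its good edges are $xz$ and $xz'$, so its page is $x$. In the same way, $w$ is the page of $wzz'$. Both paths therefore have the stated form.

Among any three paths, two would have the same starting point and different centres. The third cannot share that starting point, by Lemma 1(a). Nor can it start at the other end of the spine, since its centre would have to equal both of theirs. ∎

### 4.3 We define a system of weights

**Dividing the vertices into units.** Give each spine $uu'$ a weight $\gamma(uu')\ge0$. Let $h(v)$ be the total weight of the spines containing $v$, and choose the weights to minimise $\sum_v(h(v)-1)^2$. Such least-squares decompositions are a standard device (compare [9]). Varying a single weight shows that
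$$h(u)+h(u')\ge2\quad\text{for every spine }uu',\text{ with equality if }\gamma(uu')>0.\tag{3}$$
If $h(v)>0$, then $v$ lies on a spine of positive weight, so $h(v)<2$. It follows from (3) that $0<h(v)<2$ for every vertex on a spine.

Each spine $uu'$ of positive weight gives a *proper unit* $A$. Label it so that $h(u)\ge h(u')$, and put
$$\mu_A=\gamma(uu')/h(u),\qquad j_A=h(u)/h(u')\ge1.$$
The unit has a *first end* at $u$ of mass $\mu_A$, and a *second end* at $u'$ of mass $j_A\mu_A$.

A vertex on no spine gives a *trivial unit*, with two ends at that vertex, each of mass $1/2$. The masses of the ends at any vertex now add up to 1.

**Weights on the vertices.** Define a continuous decreasing function $\ell:[1,\infty)\to(0,1]$ by
$$\ell(j)=\frac{j+2}{2j+1}\quad(1\le j\le2),\qquad\ell(j)=\frac4{j+3}\quad(j\ge2).$$
Put $g(v)=0$ if $v$ is on no spine. Otherwise, writing $h=h(v)$, put
$$g(v)=\ell\Big(\frac{2-h}h\Big)\quad\text{if }h\le1,\qquad g(v)=2-\ell\Big(\frac h{2-h}\Big)\quad\text{if }h\ge1.$$
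This is an increasing function of $h$, and its values at $h$ and $2-h$ add up to 2. By (3), $g(u)+g(u')\ge2$ on every spine. At the first and second ends of a proper unit $A$, the values of $g$ are $2-\ell(j_A)$ and $\ell(j_A)$.

Finally, put
$$\phi(v)=\max\Big(1-\frac{g(v)}2,\frac12\Big),\qquad\chi(v)=\max\Big(\frac{\phi(v)^2}2,\frac14\Big)\le\phi(v)^2.$$
A kept triangle with spine $uu'$ and page $p$ satisfies $(g(u)+g(u'))\phi(p)+g(p)\ge2$. Summing over the kept triangles,
$$2t'\le\sum_{u\to p}\Big(g(u)\phi(p)+\frac{g(p)}2\Big).\tag{4}$$

**Two numerical parameters.** Write $\lambda(j)=\sqrt{(2-\ell(j))^2+j^2\ell(j)^2}$. The function $\ell$ was chosen to make the next lemma true.

**Lemma 4.** *For every $j\ge1$ there are $\theta>0$ and $s\ge2$ such that, with $m=1+j-\theta/2$,*

(i) $s\theta\ge2\lambda^2$,

(ii) $s\le2m$,

(iii) $j/2\le m-s/4$,

(iv) $\frac14+j(1-\ell/2)^2\le m-s/4$.

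*Proof.* **Case 1: $j\le2$.** Take $\theta=2$ and $s=2j$, so that $m=j$. Then (ii) and (iii) are equalities. Since $2-\ell=3j/(2j+1)$, inequalities (i) and (iv) reduce respectively to
$$(j-1)^2(j-2)\le0\qquad\text{and}\qquad(j-1)(j^2-3j-1)\le0.$$
Both hold on $[1,2]$.

**Case 2: $j\ge2$.** Take $\theta=\lambda$ and $s=2\lambda$. Then (i) is an equality, and $m-s/4=1+j-\lambda$. We have $0<\ell\le4/5$ and $j=4/\ell-3$, so
$$\lambda^2=(2-\ell)^2+(4-3\ell)^2.$$
As a function of $\ell$, $\lambda$ is convex. Its value at $0$ is $\sqrt{20}<9/2$, and its value at $4/5$ is $2$. Using convexity and then AM–GM,
$$\lambda\le\frac92-\frac{25}8\ell\le\frac2\ell-\frac12=1+\frac j2.$$
This is (iii). It also gives $3\lambda/2\le1+j$, which is (ii).

Inequality (iv) says that $4\lambda\le19-16\ell+3\ell^2$, and the right side is positive. Putting $x=3\ell-2\le1$, we have
$$9\big((19-16\ell+3\ell^2)^2-16\lambda^2\big)=9+8x+42x^2-24x^3+x^4\ge9+8x+18x^2>0.$$
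This proves (iv). ∎

For a proper unit $A$, let $\lambda_A,\theta_A,s_A,m_A$ be these parameters at $j=j_A$. For a trivial unit put $\mu_A=m_A=1$ and $\theta_A=s_A=0$.

For any unit $A$, and any end $e$ of $A$ with mass $\mu_e$ at a vertex $v$, define
$$x_A=\mu_Am_A,\qquad\sigma_A=\frac{s_A}{2m_A},\qquad b_e=\frac{\mu_e\phi(v)^2}{x_A},\qquad c_e=\frac{\mu_e\chi(v)}{x_A}.$$
If $e,e'$ are the two ends of $A$, in either order, then
$$0\le\sigma_A\le1,\qquad c_e\le b_e,\qquad b_e+b_{e'}\le1-\frac{\sigma_A}2,\qquad c_e\le\frac12\Big(1-\frac{\sigma_A}2\Big),\qquad c_e+c_{e'}\le\frac12.\tag{5}$$

For a trivial unit this is immediate. For a proper unit, the first end has $\phi^2=\chi=1/4$, and the second has $\phi=1-\ell/2$. The first four statements then follow from (ii)–(iv) and $\chi\le\phi^2$. For the last one, note that
$$m_A(c_e+c_{e'})\le\tfrac14+\tfrac12\big(m_A-s_A/4\big)\le m_A/2,$$
because $s_A\ge2$.

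### 4.4 Counting the weighted paths

Let $A$ be a proper unit whose ends lie in the parts $U$ and $U'$. Let $Z_2$ be the set of vertices whose part is adjacent in $\mathcal C$ to both $U$ and $U'$. Let $Z_1$ be the set of those whose part is adjacent to exactly one of them. Put
$$\rho_A=\sum_{z\in Z_2}\phi(z)^2+\sum_{z\in Z_1}\chi(z)\le n.$$

**Lemma 5.** $\displaystyle 2t'\le\sqrt2\sum_{A\text{ proper}}\mu_A\lambda_A\sqrt{\rho_A}+O(K^2n^{5/4}).$

*Proof.* Group the proper units into at most $K^2$ classes, according to the ordered pair $(U,U')$. Fix a class. Its members share $Z_1$, $Z_2$ and a common value $\rho$ of $\rho_A$.

Give an end $e$ at a vertex $v$ the weight $a_e=\mu_eg(v)$. The two weights of a unit $A$ form a vector of Euclidean length $\mu_A\lambda_A$, and each is at most $4\mu_A$. Let $a(v)\le2$ be the total weight at $v$ of the ends in this class. Put
$$\operatorname{out}(z)=\sum_{v\to z}a(v),\qquad\operatorname{in}(z)=\sum_{z\to v}a(v).$$
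Both vanish outside $Z_1\cup Z_2$, because the edges of $H$ are good.

Give a walk $vzw$ in $H$ the *value* 2 if $z\in Z_1$ and the walk is not of the form $v\leftarrow z\to w$. Give every other walk the value 1. Let $W$ be the sum, over all such walks, of $a(v)a(w)$ times the value.

**Counting by centres.** We have
$$\begin{aligned}W&=\sum_{z\in Z_2}(\operatorname{out}+\operatorname{in})^2+\sum_{z\in Z_1}\big(2(\operatorname{out}+\operatorname{in})^2-\operatorname{in}^2\big)\\&\ge\sum_{z\in Z_2}(\operatorname{out}+\operatorname{in})^2+\sum_{z\in Z_1}\big(\sqrt2\operatorname{out}+\operatorname{in}\big)^2.\end{aligned}$$
Now $\phi\ge1/2$ and $\sqrt\chi=\max(\phi/\sqrt2,1/2)$. So Cauchy–Schwarz gives
$$\sum_z\Big(\phi(z)\operatorname{out}(z)+\tfrac12\operatorname{in}(z)\Big)\le\sqrt{\rho W}.\tag{6}$$

**Counting by endpoints.** Expand $W$ over ordered pairs of units $A,B$ in the class. Call the pair *close* if some end of $A$ is at a vertex equal or adjacent in $G$ to the vertex of some end of $B$.

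Suppose first that the pair is not close. Form the $2\times2$ matrix whose entries are the total values of the walks between an end of $A$ and an end of $B$. By Lemma 3, at most two walks go from the ends of $A$ to a given end of $B$. If there are two, then either their common centre lies in $Z_2$, or both have the form $v\leftarrow z\to w$. In either case each has value 1.

Thus every column sum is at most 2, and by symmetry so is every row sum. The matrix therefore has operator norm at most 2. The pair contributes at most $2\mu_A\lambda_A\mu_B\lambda_B$ to $W$.

Close pairs contribute $O(n^{3/2})$ in total. Indeed, walks whose endpoints are equal or adjacent contribute $O(e(G))$ by Lemma 1(b). The remaining walks for a close pair contribute $O(\mu_A\mu_B)$ by Lemma 1(a). The numbers $\mu_A$ of the proper units with an end at a given vertex add up to at most 1, so the sum of $\mu_A\mu_B$ over close pairs is at most $n+2e(G)$.

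We conclude that
$$\sqrt W\le\sqrt2\sum_{A\text{ in the class}}\mu_A\lambda_A+O(n^{3/4}).$$
Insert this into (6) and sum over the classes. The functions $a$ add up to $g$, so the left sides add up to the right side of (4). ∎

### 4.5 Using the Motzkin–Straus argument on the units

A *link* between two units is a pair of ends, one from each, whose parts are adjacent in $\mathcal C$. The two ends of a single unit lie in the same part or in parts with a common neighbour. For a proper unit, the part of one of its pages is such a neighbour. Since $\mathcal C$ has no loops or triangles, no unit has a link to itself.

Take three distinct units and choose a link for each of the three pairs. Call one of these units *straight* if both of its chosen links use the same end. Then
$$\text{at most one of the three units is straight.}\tag{7}$$
Otherwise, joining the ends of the remaining unit if necessary, we would obtain a closed walk of length 3 or 5 in $\mathcal C$.

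For units $A$ and $B$, define $R(A,B)$ as a sum over the ends $e$ of $B$. An end contributes $b_e$ if it is linked to both ends of $A$, contributes $c_e$ if it is linked to exactly one, and contributes $0$ otherwise. Then $R(A,A)=0$, and for every proper unit $A$,
$$\rho_A=\sum_Bx_BR(A,B).\tag{8}$$
Put $\omega(A,B)=\sigma_AR(A,B)+\sigma_BR(B,A)$.

**Lemma 6.** *Summing over unordered pairs of distinct units,*
$$\sum_{\{A,B\}}\omega(A,B)\,x_Ax_B\le\frac14\Big(\sum_Ax_A\Big)^2.$$

*Proof.* By (5),
$$\omega(A,B)\le\sigma_A(1-\sigma_B/2)+\sigma_B(1-\sigma_A/2)=1-(1-\sigma_A)(1-\sigma_B)\le1.$$
If there is just one link between $A$ and $B$, the bound on $c_e$ in (5) halves this estimate, so $\omega(A,B)\le1/2$.

Let $\Lambda$ be the maximum of $\sum_{\{A,B\}}\omega(A,B)\xi_A\xi_B$ over nonnegative vectors $\xi$ with sum 1. We must show that $\Lambda\le1/4$. Following Motzkin and Straus [13], choose a maximiser with smallest support, and consider only the units in that support.

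Every two of these units have a link. Otherwise the form would be linear under shifting weight between them, and we could shrink the support. Optimality also gives
$$\sum_B\omega(A,B)\xi_B=2\Lambda\qquad\text{for each }A\text{ in the support.}\tag{9}$$
If the support has at most two units, then $\Lambda\le1/4$. So assume that it has at least three.

**Case 1: Every pair has exactly one link.** Then $\omega\le1/2$ throughout, and $\Lambda\le\frac12\sum_{\{A,B\}}\xi_A\xi_B\le\frac14$.

**Case 2: Some pair $A,B$ has two links with no common end.** Let $C$ be any third unit. Choose a link between $B$ and $C$, and then a link between $A$ and $B$ that makes $B$ straight.

Suppose there were two links between $A$ and $C$. They would use both ends of $A$ or both ends of $C$, so one of them would make $A$ or $C$ straight. This contradicts (7). Hence $A$ and $C$ have just one link, and by symmetry so do $B$ and $C$.

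It follows that $\omega(A,C)+\omega(B,C)\le1$. This inequality also holds when $C$ is $A$ or $B$. Adding the equations (9) for $A$ and $B$ gives $4\Lambda\le1$.

**Case 3: Neither of the previous cases holds.** Then some pair $A,B$ has exactly two links, and they share an end. Say that the end $e$ of $A$ is linked to both ends of $B$.

Let $C$ be a third unit. Whichever links at $C$ we choose, we can make $B$ straight. By (7), $A$ is therefore linked to $C$ only through its other end $e'$. Also, $C$ uses only one of its ends for links to $A$, and only the other for links to $B$.

Suppose there were a fourth unit $C'$, and choose a link between $C$ and $C'$. In the triple $A,C,C'$, the unit $A$ is straight. By (7), the chosen link uses the ends of $C$ and $C'$ that are linked to $B$. But then both $C$ and $C'$ are straight in the triple $B,C,C'$, contradicting (7). So the support is $\{A,B,C\}$.

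Each end of $B$ is linked to at most one end of $A$ and to at most one end of $C$. By (5), $R(A,B)$ and $R(C,B)$ are at most $1/2$. Each of $A$ and $C$ uses different ends for its two neighbours, so (5) also gives
$$R(B,A)+R(C,A)\le1-\frac{\sigma_A}2,\qquad R(B,C)+R(A,C)\le1-\frac{\sigma_C}2.$$
Consequently
$$\omega(A,B)+\omega(B,C)+\omega(A,C)\le\frac{\sigma_A}2+\frac{\sigma_C}2+\Big(1-\frac{\sigma_A}2\Big)+\Big(1-\frac{\sigma_C}2\Big)=2.$$
Each of the three coefficients lies in $[0,1]$. Hence $\Lambda$ is at most the sum of the two largest of $\xi_A\xi_B$, $\xi_B\xi_C$ and $\xi_A\xi_C$. That sum has the form $\xi(1-\xi)$, so it is at most $1/4$. ∎

### 4.6 Upper bound on the number of triangles

Put $y=\frac12\sum_A\mu_A\theta_A$. The masses of all the ends add up to $n$, so
$$\sum_Ax_A=n-y.$$
In particular $0\le y\le n$. Since $\mu_As_A=2\sigma_Ax_A$, equation (8) and Lemma 6 give
$$\sum_{A\text{ proper}}\mu_As_A\rho_A=2\sum_{\{A,B\}}\omega(A,B)x_Ax_B\le\frac{(n-y)^2}2.$$
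By Lemma 4(i) and Cauchy–Schwarz,
$$\Big(\sqrt2\sum_{A\text{ proper}}\mu_A\lambda_A\sqrt{\rho_A}\Big)^2\le\Big(\sum_{A\text{ proper}}\mu_A\theta_A\Big)\Big(\sum_{A\text{ proper}}\mu_As_A\rho_A\Big)\le y(n-y)^2\le\frac{4n^3}{27}.$$
Lemma 5 and (2) now show that
$$t(G)\le\frac{n^{3/2}}{3\sqrt3}+2\eta n^{3/2}+O(K^2n^{5/4}).$$
Here $K$ depends only on $\eta$, and $\eta>0$ was arbitrary. Together with the example in Section 1, this proves Theorem 1.

For Theorem 2, recall that every edge of $G$ lies in a triangle and that no triangle has three good edges. Hence $e(G)\le2t(G)+\eta n^{3/2}$, and the upper bound follows from Theorem 1. The example has $\big(\frac2{3\sqrt3}+o(1)\big)n^{3/2}$ edges in triangles, which gives the matching lower bound. ∎
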